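# THE COMPLEXITY OF ROBUST CLUSTER ANALYSIS WITH UNKNOWN COVARIANCE

Claude

*Autonomous unpublished manuscript*

Suppose that a data set in $\mathbb R^d$ consists of a fraction $\varepsilon$ of arbitrary outliers and of observations from $g$ normal populations with weights $w_1,\dots,w_g$, unknown means and a common, unknown covariance matrix. We show that one index,
$$\iota=\min_j\Big\{\log\frac1{w_j}+\frac1{w_j}\Big(\varepsilon+\sum_{l:\,w_l<w_j}w_l\Big)\Big\},$$
governs the cost of fitting this model. For every weight vector, the mixture density can be estimated with squared Hellinger error $4\varepsilon+\delta$ in time $(2d)^{\mathrm{poly}(\iota,\log(g/\delta))}$, apart from a factor logarithmic in the range of the variances. The populations need not be separated, and their covariance matrices may differ by a bounded factor. Separated populations are also clustered. Conversely, for every weight vector and large $d$, statistical query algorithms have cost $d^{\Omega(\iota)}$. With equal weights, quasi-polynomial time thus suffices up to an outlier fraction $\mathrm{polylog}(g)/g$ and, for such algorithms, no further.

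**1. Introduction.** Gallegos and Ritter (2005) studied $g$ normal populations with a common covariance matrix in the presence of spurious outliers. They derived the trimmed determinant criterion and computed its breakdown points. Later work allowed the covariance matrices to differ by a bounded factor; see García-Escudero, Gordaliza, Matrán and Mayo-Iscar (2008) and, for the affine invariant constraint used here, Gallegos and Ritter (2009). In practice these criteria are optimized by local search from many random starts, with no bound on the number of starts needed. This paper asks when the underlying model can be fitted efficiently by any method.

If the covariance matrix is *known* and there are no outliers, the density can be estimated in quasi-polynomial time [Diakonikolas and Kane (2020)] and even in polynomial time [Do and Dao (2026)]. If it is *unknown*, the available algorithms are exponential in $g$. This holds for the robust method of Bakshi et al. (2022), and for that of Chen, Kontonis and Shah (2024), which takes time $d^{\mathrm{poly}(g/\delta)}$ on well-conditioned mixtures. Some such cost seems unavoidable. Thin "parallel pancakes" can imitate a single normal law so well that statistical query algorithms need $d^{\Omega(g)}$ operations [Diakonikolas, Kane and Stewart (2017)]; Bruna, Regev, Song and Tang (2021) give cryptographic evidence to the same effect.

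Buhai and Steurer (2023) noticed that these examples need very small weights. When all weights are at least $1/\mathrm{poly}(g)$, they separate some pair of populations in quasi-polynomial time, and they cluster completely if the means are collinear or close together. They also observed that outliers can imitate small weights. Anderson, Bafna, Buhai, Kothari and Steurer (2024) cluster well-separated populations in time $d^{O(\log^2(1/w_{\min}))}$ times a tower of exponentials in $1/w_{\min}$. Diakonikolas, Kane, Karmalkar, Lee and Pittas (2025) proved a lower bound $d^{\Omega(\log g)}$ for equal weights and gave a test for collinear means when most weights are equal. They asked for a characterization of the complexity of *learning* the common-covariance model, with arbitrary means, as a function of the weights.

We answer this question up to a polynomial in the exponent, and for every level of contamination at once. The index $\iota$ is small if some population is neither exponentially light nor outweighed many times by the outliers and the populations lighter than itself. In that case the model can be fitted in quasi-polynomial time (Theorem 2.1). Otherwise, statistical query algorithms cannot fit it at that cost (Theorem 2.2).

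The main step, in Section 3, estimates the covariance matrix up to a polynomial factor in $\iota$. It uses the extreme tail of each projection of the data. If the variance in a direction is very small, a few short intervals cover most of this tail. If it is not, this is impossible, because a normal tail has a moderate hazard rate. We prove both statements within the sum-of-squares system, so that semidefinite programs find the directions in which a trial matrix is wrong. This way of turning proofs into clustering algorithms goes back to Hopkins and Li (2018) and Kothari, Steinhardt and Steurer (2018). Polynomial certificates of anti-concentration were introduced by Karmalkar, Klivans and Kothari (2019) and Raghavendra and Yau (2020).

Section 4 passes from this estimate to a density and a partition. As in Chen, Kontonis and Shah (2024) and Gatmiry, Kelner and Lee (2024), rough parameter estimates are refined by local polynomial approximation. Section 5 proves the lower bound by packing the weights into a quadrature rule.

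The results are about complexity, not practice. The exponents are large, and the upper and lower bounds agree only up to a polynomial in the exponent. The estimated density is not itself a mixture of $g$ normal laws, and we do not minimize the trimmed determinant criterion.

1.1. *General notation and preliminaries.* The letters $C$ and $c$ denote positive universal constants, which may change from line to line. For symmetric matrices, $A\le B$ refers to the positive semi-definite ordering. The symbol $|\cdot|$ is the Euclidean or Frobenius norm. For densities, we put
$$\operatorname{aff}(p,q)=\int\sqrt{pq},\qquad d_{\rm Bhatt}=1-\operatorname{aff}.$$
Thus $d_{\rm Bhatt}$ is the squared Hellinger distance. Its square root is a metric, and $d_{\rm Bhatt}\le d_{\rm TV}\le\sqrt{2d_{\rm Bhatt}}$.

A *system* is a finite set of polynomial equations. A constraint $p\ge0$ stands for $p=t^2$ with a new variable $t$, and a *Boolean* variable satisfies $y^2=y$. Given a degree $\ell$, we write $p\preceq q$ if $q-p$ is a sum of squares plus a polynomial combination of the equations, all terms having degree at most $\ell$. A *pseudo-expectation* is a linear functional $\tilde E$ on the polynomials of degree at most $\ell$ such that $\tilde E1=1$ and $\tilde Ep\ge0$ whenever $p\succeq0$. Every real solution of the system defines one. Pseudo-expectations satisfy the Cauchy–Schwarz inequality and are found by semidefinite programming. We use two standard rules, subject to the degree bound.

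(S1) Relations $\preceq$ may be added, and multiplied by any polynomial $\succeq0$.

(S2) Nonnegative polynomials in one variable and nonnegative binary forms are sums of squares. By the Markov–Lukács theorem, a polynomial inequality valid on an interval or half-line may be applied to any polynomial certified to lie there. If this certificate carries a Boolean factor, so does the conclusion.

In particular, $(a+b)^{2k}\preceq2^{2k-1}(a^{2k}+b^{2k})$.

Running times count real operations, including roots and exponentials. As is customary for this method, a semidefinite program is charged a polynomial in its size, and rounding errors are not analyzed.

**2. The model and its complexity index.**

2.1. *The model and the main results.* The data $x_1,\dots,x_n\in\mathbb R^d$ consist, in unknown order, of $r$ regular observations and $n-r$ outliers. The regular observations are independent with density
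$$f=\sum_{j=1}^gw_j\varphi_j,\qquad\varphi_j=N_d(\mu_j,V_j),\qquad w_j>0.$$
The outliers are arbitrary and may depend on the regular observations. Put $\varepsilon=(n-r)/n\le1/2$. The means are unrestricted. For some $\kappa\ge1$ and $\Lambda\ge2$ we assume
$$V_j\le\kappa V_l,\qquad \Lambda^{-1}I\le V_j\le\Lambda I\qquad\text{for all }j,l.\tag{1}$$
A common covariance matrix is the case $\kappa=1$. The number $\Lambda$ only serves to start an iteration.

With $W(w)=\sum_{l:\,w_l<w}w_l$, the *complexity index* is
$$\iota=\min_j\Big\{\log\frac1{w_j}+\frac{\varepsilon+W(w_j)}{w_j}\Big\}.$$
For every $m\ge\iota$ there is a number $w$, namely a minimizing weight, such that
$$e^{-m}\le w\le\max_jw_j,\qquad\varepsilon+W(w)\le mw.\tag{2}$$

THEOREM 2.1 (Upper bound). *Let $0<\delta\le1/2$, let $m\ge C+\iota+\kappa+\log(g/\delta)$ be an integer, let $w$ satisfy* (2), *and let $n\ge(2d)^{m^C}$. Given the data and $g,\delta,m,w,\Lambda$, an algorithm with running time $n^{m^C}\log\Lambda$ achieves the following with probability at least $0.9$.*

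(a) *It lists at most $\exp(m^C)$ matrices, one of which, $S$, satisfies $m^{-C}S\le V_j\le S$ for all $j$. If $w\le1/(20m)$, the list has a single entry.*

(b) *It computes an explicit density $\hat f$ with $d_{\rm Bhatt}(f,\hat f)\le4\varepsilon+\delta$.*

(c) *It computes a partition of the data for each listed matrix. Suppose that $\operatorname{aff}(\varphi_j,\varphi_l)\le\exp(-m^C)$ for all $j\ne l$. Then distinct, possibly empty, cells of the partition belonging to $S$ can be assigned to the populations so that at most $(\varepsilon+\delta)n$ regular observations lie outside the cell of their population.*

A *statistical query algorithm* sees a law only through the expectations of functions with values in $[-1,1]$. Each is returned up to a tolerance, which corresponds to a sample whose size is the inverse square of that tolerance.

THEOREM 2.2 (Lower bound). *Let any weights $w_1,\dots,w_g$ and any $\varepsilon\le1/2$ with index $\iota\ge C$ be given, and let $d\ge(\iota\log d)^2$. There are mixtures $f_v$ and outlier laws $Q_v$, indexed by unit vectors $v\in\mathbb R^d$, with the following properties.*

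(a) *The mixture $f_v$ has the given weights and satisfies* (1) *with $\kappa=1$ and $\Lambda=g^4e^{4\iota}$. Its populations have pairwise affinities at most $\exp(-g^2e^{\iota})$.*

(b) *A statistical query algorithm that distinguishes the laws $(1-\varepsilon)f_v+\varepsilon Q_v$ from $N_d(0,I)$ needs $2^{d^c}$ queries or a tolerance at most $d^{-c\iota}$.*

(c) *The same holds for one that estimates every such contaminated mixture with these weights to within $1/5$ in $d_{\rm Bhatt}$.*

COROLLARY 2.1. *Let $g\to\infty$, $d=g^3$, $\kappa=1$, $\log\Lambda=g^2$ and $\varepsilon\le1/25$. If $\iota\le(\log g)^{O(1)}$, then error $1/5$ is attained in time $\exp((\log g)^{O(1)})$. Otherwise no statistical query algorithm attains it at such a cost.*

This follows from the two theorems, since $\iota\le\log g+2g$.

REMARKS. (a) *Equal weights.* Here $\iota=\log g+\varepsilon g$. The outliers may therefore outnumber a cluster by a polylogarithmic factor while the cost remains quasi-polynomial. In the sense of Corollary 2.1, $\mathrm{polylog}(g)/g$ is the computational breakdown point of the model.

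(b) *Mostly equal weights.* Let $\varepsilon=0$ and let all but $g'$ weights be equal. Then $\iota=O(g'+\log g)$: use the common weight if it is at least $1/(2g)$, and the largest weight otherwise. This is the setting of the test of Diakonikolas et al. (2025). Theorem 2.1 provides an estimator, for arbitrary means.

(c) *Unknown $w$.* If $w$ satisfies (2), every number in $[w/2,w]$ does so with $2m$ in place of $m$. One may thus try $O(m)$ powers of two and pool the lists. Each run is stopped after the number of steps stated in Theorem 3.1.

2.2. *Typical samples.* From now on, $m$ is as in Theorem 2.1 and exceeds a large universal constant. Put
$$\ell=m^{53},\qquad J=2mw.$$
Let $I_j$ index the observations from population $j$, let $\pi_j=\#I_j/n$, and write $x_i=\mu_j+V_j^{1/2}\zeta_i$ for $i\in I_j$. The symbol $\operatorname{Av}$ denotes the average over $i\in I_j$, or over $(i,i')\in I_j^2$. Call a population *heavy* if $w_j\ge w$. Outliers and observations from the other populations are called *clutter*.

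With probability at least $0.95$, the following statements hold for all $j$ with $w_j\ge e^{-m}$.

(T1) We have $\pi_j\ge0.4w_j$. The clutter comprises at most $Jn$ observations. The populations lighter than $\delta/g$ contribute at most $2\delta n$.

(T2) The empirical moments of $(\zeta_i)_{i\in I_j}$ of order at most $\ell$ are within $(2d\ell)^{-\ell}$ of the standard normal moments.

(T3) Relative frequencies, within $I_j$ and within the regular sample, are within $e^{-2m}$ of the corresponding probabilities. This holds uniformly over half-spaces, slabs, unions of $L$ sets $\{q_a\ge0\}$, and sets $\{\sum_{a\le L}p_ae^{q_a}>0\}$. Here the $q_a$ are quadratic and the $p_a$ are polynomials, with the bounds $L\le\exp(m^{O(1)})$ and $\deg p_a\le m^{O(1)}$ that arise in Section 4.

Indeed, (T1) follows from (2) and Hoeffding's inequality, and (T2) from Chebyshev's. For (T3), we use the theorem of Karpinski and Macintyre (1997) in the form of Anthony and Bartlett [(1999), Theorem 8.14]. It states that a class of sets with $k$ real parameters, for which membership is decided by $k$ arithmetic operations, comparisons and exponentials, has Vapnik–Chervonenkis dimension $k^{O(1)}$. In our case $k=(2d)^{m^{O(1)}}$, independently of $n$. We assume (T1)–(T3) throughout Sections 3 and 4.

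LEMMA 2.1. *Put $\vartheta=(2d\ell)^{-\ell/2}$. Let $p(\zeta,\zeta';a)$ be a polynomial of degree at most $\ell/10$ whose coefficients have absolute sum at most $(2d\ell)^{\ell/10}$. Let $\Delta(a)$ be the difference between $\operatorname{Av}p(\zeta_i,\zeta_{i'};a)$ and its expectation for independent standard normal $\zeta,\zeta'$. If $p$ has degree at most $2k$ in $a$, then $\pm\Delta\preceq\vartheta(1+|a|^2)^k$. If $p$ is homogeneous of degree $2k$ in $a$, then $\pm\Delta\preceq\vartheta|a|^{2k}$.*

PROOF. By (T2), the coefficients of $\Delta$ have absolute sum at most $\vartheta$. Write each monomial as a product $bb'$ of two monomials of degree at most $k$, or exactly $k$, and use $\pm2bb'\preceq b^2+b'^2$. $\square$

For a vector of variables $u$, put $\eta_i=u^T(x_i-\mu_j)$ and $\sigma_j^2=u^TV_ju$. Apply the lemma with $a=V_j^{1/2}u$. Since $(2k-1)!!\le k^k$, we obtain
$$\operatorname{Av}\eta_i^{2k}\preceq2(k\sigma_j^2)^k,\qquad\operatorname{Av}(\eta_i-\eta_{i'})^{2k}\preceq2(2k\sigma_j^2)^k\qquad(k\le\ell/40).\tag{3}$$

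**3. Estimation of scale.** In Sections 3.1 and 3.2 we assume $w\le1/(20m)$, so that $J\le1/10$. Fix a positive definite trial matrix $S$ and write $\sigma^2=\sigma_1^2$. By (1),
$$\sigma^2/m\preceq\sigma_j^2\preceq m\sigma^2 .$$
We set up two systems, both used with degree $\ell$. The first finds directions in which the populations are much wider than $S$ indicates. The second finds directions in which they are much narrower.

3.1. *Wide directions.* The system $\mathcal W(S)$ asks for many observations with few neighbors in the direction $u$. Its variables are $u\in\mathbb R^d$ and Boolean $y_i,z_{ii'}$. Its constraints are
$$u^TSu=1,\qquad\sum_iy_i\ge2Jn,\qquad\sum_{i'}(1-z_{ii'})\le wn/5,$$
$$y_iz_{ii'}\big((u^T(x_i-x_{i'}))^2-m^4\big)\ge0 .$$

LEMMA 3.1. (a) *If $\mathcal W(S)$ has no pseudo-expectation, then $V_1\le m^9S$.*

(b) *If $V_1\le2m^9S$ and $\tilde E$ is a pseudo-expectation, then $G=\tilde E\,uu^T$ satisfies $G\ge0$, $\operatorname{tr}SG=1$ and $\operatorname{tr}V_1G\ge2$.*

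PROOF. (a) Suppose that $u^TSu=1$ and $\sigma^2>m^9$, so that $\sigma_j>m^4$ for all $j$. We construct a real solution. Let
$$F=\sum_{j\text{ heavy}}\pi_jN_1(u^T\mu_j,\sigma_j^2).$$
Its mass is at least $1-J$, so we may choose $b$ with $F[b,\infty)=4J$.

At a point $x\le\sqrt{2m}$, the standard normal density is at most $\sqrt{2m}+1$ times the tail probability beyond $x$. At larger $x$ it is at most $e^{-m}\le J$. Hence, on $[b,\infty)$, the density of $F$ is at most $(4\sqrt{2m}+5)J/m^4$. Divide this half-line into cells of length $m^2$. By (T3), each cell contains the projections of at most $wn/100$ observations from heavy populations.

Discard the first cell. Discard also every cell which, together with its two neighbors, contains more than $wn/10$ clutter points. At most $30J/w+1$ cells are discarded, and they contain at most $Jn$ observations from heavy populations. At least $2Jn$ observations remain in the other cells. Each of them has at most $wn/5$ observations at projected distance less than $m^2$. Set $y_i=1$ for the remaining observations, and $z_{ii'}=0$ exactly for these close pairs.

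(b) Let $j$ be heavy and put $Y_j=\operatorname{Av}y_i$. By (T1), the average of $z_{ii'}$ over $i'\in I_j$ is $\succeq1/2$ for each $i$. The last constraint and (3) give
$$\tfrac12m^{4m}Y_j\preceq\operatorname{Av}(\eta_i-\eta_{i'})^{2m}\preceq2(2m^2\sigma^2)^m .$$
Moreover, $\sum_{j\text{ heavy}}\pi_jY_j\succeq J\ge4e^{-m}$. Therefore $\nu=6\sigma^2/m^2$ satisfies $\nu^m\succeq1$. By hypothesis, $0\preceq\nu\preceq m^8$.

Put $h(\nu)=(1-\nu/m^8)^{m^9}$. On $[0,m^8]$ we have
$$1-(m+1)\nu\le(1-\nu^m)h(\nu).$$
For $\nu\le1$ this follows from $1-m\nu\le h\le1$, and for $\nu\ge1$ from $\nu^mh\le\nu^me^{-m\nu}\le1$. The right-hand side is $\preceq0$, so $\tilde E\nu\ge1/(m+1)$ by (S2). Thus $\tilde E\sigma^2\ge m^2/(6m+6)\ge2$. $\square$

3.2. *Narrow directions.* Put
$$A=m^{-19},\qquad B=m^7.$$
The system $\mathcal N(S)$ asks for $m^3$ windows of length $2A$ that cover a fixed proportion of an upper tail of the projected data. Its variables are $u$, centers $b_k$ for $1\le k\le m^3$, and Boolean $y_{ki},z_i,t_{ki}$. With the abbreviations
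$$\xi_{ki}=u^Tx_i-b_k,\qquad M=\frac1n\sum_{k,i}y_{ki},$$
the constraints are $u^TSu=1$ and
$$y_{ki}(A^2-\xi_{ki}^2)\ge0,\qquad\sum_ky_{ki}\le1,\qquad M\ge2J,\tag{4}$$
$$(1-z_i)(-3mA-\xi_{ki})\ge0,\qquad\frac1n\sum_iz_i\le4M,\tag{5}$$
$$t_{ki}(B^2-\xi_{ki}^2)\ge0,\qquad(1-t_{ki})(\xi_{ki}^2-B^2)\ge0.\tag{6}$$
Thus $y$ marks the covered observations and $z$ marks the tail. The constraints (6) can always be met. They let the proof tell the populations near a window from those far away, whose means are unbounded.

LEMMA 3.2. (a) *If $\mathcal N(S)$ has no pseudo-expectation, then $V_1\ge m^{-41}S$.*

(b) *If $V_1\le m^9S$ and $\tilde E$ is a pseudo-expectation, then $G=\tilde E[Muu^T]/\tilde EM$ satisfies $G\ge0$, $\operatorname{tr}SG=1$ and $\operatorname{tr}V_1G\le1/4$.*

PROOF. (a) Suppose that $u^TSu=1$ and $\sigma^2<m^{-41}$, so that $\sigma_j<A/m$ for all $j$. By (T3), at most $Jn$ observations from heavy populations have $|\eta_i|>A$.

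Order the heavy populations by decreasing $u^T\mu_j$, and take the shortest initial segment with $\sum\pi_j\ge5J$. By (T1), it has at most $25m+1$ members. Let $b$ be the projected mean of its last member. Put $a_s=b-A-3mAs$, and let $F_s$ be the fraction of observations with $u^Tx_i\ge a_s$. Since $F_0\ge4J\ge e^{-m}$, there is an $s<2m$ with $F_{s+1}\le2F_s$.

As centers, take the projected means of the segment and the points $a_s,a_s+A,\dots,b$. These are fewer than $m^3$; repeat one as needed. Their windows cover every observation with $u^Tx_i\ge a_s$ that comes from a heavy population and has $|\eta_i|\le A$. Assigning each covered observation to one window, we obtain
$$M\ge F_s-2J\ge F_s/2\ge2J.$$
Set $z_i=1$ exactly if $u^Tx_i\ge a_{s+1}$. All centers are at least $a_s$, and $F_{s+1}\le4M$. Hence (5) holds, and the system has a real solution.

(b) By hypothesis, $\sigma_j^2\preceq m^{10}$. Fix a window $k$ and a heavy population $j$, and drop the index $k$. For $i\in I_j$ we have $\xi_i=\mu+\eta_i$, where $\mu=u^T\mu_j-b_k$. Put
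$$Y=\operatorname{Av}y_i,\quad Z=\operatorname{Av}z_i,\quad T=\operatorname{Av}t_i,\qquad N=m^{52},\quad D=m^{32},\quad\tau=e^{1-2m}.$$
Steps 1–3 establish the bound on the hazard rate
$$\sigma_j^2Y\preceq2AB^2(Z+J).\tag{7}$$
All degrees that occur are $O(N)$ and therefore less than $\ell$.

*Step 1. A polynomial step function.* Let
$$\psi(\xi)=\frac1A\int_{-\infty}^\xi\Big(\frac{\sin(x/mA)}{x/mA}\Big)^{2m}dx .$$
Then $0\le\psi\le\pi m$ and $\psi'\ge0$. Moreover, $\psi\le\tau$ on $(-\infty,-3mA]$, and $\psi'\ge1/(2A)$ on $[-A,A]$. The integrand is the characteristic function of a random variable bounded by $2/A$. Hence $|\psi^{(s)}|\le(2/A)^s$ for $s\ge1$.

Let $P$ be the Taylor polynomial of $\psi$ at zero of degree $N$, and put $R(\xi)=1+(\xi/D)^{4N}$. Since $s!\ge(s/e)^s$ and $2e/(AN)\le1/(2D)$, Lagrange's remainder gives
$$(P-\psi)^2\le\tau^2R,\qquad|P'-\psi'|\le\tau R\qquad\text{on }\mathbb R .$$
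By (4), (5) and (S2), at the argument $\xi_i$,
$$P'\succeq\frac{y_i}{2A}-\tau R,\qquad z_iP^2\preceq20m^2z_i+2\tau^2R,\qquad(1-z_i)P^2\preceq4\tau^2R.\tag{8}$$

*Step 2. Localization.* Write $\mu=\xi_i-\eta_i$ and multiply by $t_i$. For $1\le s\le2N$, (6) and (3) give
$$T\mu^{2s}\preceq4^s\big(B^{2s}+(sm^{10})^s\big)\le(4D/m)^{2s}.$$
Together with (3), this implies
$$T\operatorname{Av}R(\xi_i)\preceq2,\qquad T(1+\mu^2+\sigma_j^2)^N\preceq D^{2N}.\tag{9}$$
Next, $\xi_{i'}=\xi_i+\eta_{i'}-\eta_i$, so (4) and (6) give
$$y_i(1-t_{i'})B^{2m}\preceq y_i\xi_{i'}^{2m}\preceq2^{2m-1}\big(A^{2m}+(\eta_i-\eta_{i'})^{2m}\big).$$
Averaging over the pairs and using (3), we find
$$(1-T)Y\preceq2(8/m^3)^m\le\tau.\tag{10}$$

*Step 3. Stein's identity.* For normal $\eta$ with mean zero and variance $\sigma_j^2$, the expression $\sigma_j^2P'(\mu+\eta)-\eta P(\mu+\eta)$ has expectation zero. Regard it as a polynomial in $\zeta$ and $a=(\mu,V_j^{1/2}u)$. Its coefficients have absolute sum $(2d/A)^{O(N)}$, so Lemma 2.1 applies. With (9) and $\vartheta D^{2N}\le\tau$, we obtain
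$$T\sigma_j^2\operatorname{Av}P'(\xi_i)\preceq T\operatorname{Av}\eta_iP(\xi_i)+\tau.\tag{11}$$
To bound the right-hand side, use
$$2\eta_iP\preceq z_i(\eta_i^2+P^2)+\tau\eta_i^2+\tau^{-1}(1-z_i)P^2,\qquad z_i\eta_i^2\preceq B^2z_i+B^2(\eta_i/B)^{2m}.$$
By (3), $\operatorname{Av}(\eta_i/B)^{2m}\preceq\tau$ and $\operatorname{Av}\eta_i^2\preceq2m^{10}$. Hence (8) yields
$$\operatorname{Av}\eta_iP(\xi_i)\preceq B^2Z+B^2\tau\operatorname{Av}R(\xi_i).$$
Insert this bound and the first relation of (8) into (11), and apply (9). The result is
$$\sigma_j^2TY\preceq2AB^2(Z+3\tau).$$
By (10), $\sigma_j^2(1-T)Y\preceq m^{10}\tau$. The sum of these two relations gives (7), since $\tau\le AJ/4$.

*Step 4. Summation.* Multiply (7) by $\pi_j$ and sum over all heavy $j$ and all $k$. Each clutter point belongs to at most one window. Hence the sum of the terms $\pi_jY$ is $\succeq M-J\succeq M/2$. With (5), we arrive at
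$$\frac{\sigma^2M}{2m}\preceq2m^3AB^2(4M+J)\preceq\frac{9M}{m^2}.$$
Thus $\tilde E[\sigma^2M]\le\tilde EM/4$. Finally, $\tilde EM\ge2J>0$, and $G\ge0$ because $M\succeq0$. $\square$

3.3. *The reduction step and its iteration.* *Input*: A positive definite matrix $S$.

(i) If $\mathcal W(S)$ has a pseudo-expectation, take $G$ from Lemma 3.1 and replace $S^{-1}$ with $S^{-1}-G/2$.

(ii) Otherwise, if $\mathcal N(S)$ has one, take $G$ from Lemma 3.2 and replace $S^{-1}$ with $S^{-1}+G$.

(iii) Otherwise, stop.

THEOREM 3.1. *Let $w\le1/(20m)$. Started at $S=\Lambda I$, the iteration stops after at most $7d\log\Lambda$ updates. At that point, $m^{-42}S\le V_j\le m^{10}S$ for all $j$.*

PROOF. In both updates, $S^{1/2}GS^{1/2}$ is positive semi-definite with trace one. So (i) keeps $S$ positive definite and increases it, while (ii) at most halves it. By Lemma 3.1(a), step (ii) is reached only if $V_1\le m^9S$. Therefore $V_1\le2m^9S$ holds throughout, and both lemmas apply whenever they are used.

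Consider the normal likelihood loss
$$\Phi(S)=\operatorname{tr}(S^{-1}V_1)-\log\det(S^{-1}V_1)\ge d .$$
Initially it is at most $d+2d\log\Lambda$. In (i), the trace falls by at least $1$ and the determinant is multiplied by at least $1/2$. In (ii), the trace rises by at most $1/4$ and the determinant is multiplied by at least $2$. Each update thus reduces $\Phi$ by more than $0.3$. The final bounds follow from (1) and part (a) of the two lemmas. $\square$

PROOF OF THEOREM 2.1(a). If $w\le1/(20m)$, return $m^{10}S$ with $S$ from Theorem 3.1.

Otherwise, by (T1), some population supplies a fraction at least $\alpha=1/(50m)$ of the data. We then use the theorem of Ivkov and Kothari (2022), which reads as follows. Let $n\ge(2d)^{\mathrm{poly}(1/\alpha)}$ points arise from an independent sample of $N_d(\mu,V)$ by arbitrarily replacing all but $\alpha n$ of them. Then, in time $n^{\mathrm{poly}(1/\alpha)}$, one can list $\exp(\mathrm{poly}(1/\alpha))$ matrices so that, with probability at least $0.99$, one of them satisfies $\alpha^CV\le H\le\alpha^{-C}V$. Multiply the positive definite members of this list by $m\alpha^{-C}$ and apply (1). $\square$

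**4. From scale to density and clusters.** We prove parts (b) and (c) of Theorem 2.1 with $14\delta$ in place of $\delta$, which suffices. Call a population *relevant* if $w_j\ge\delta/g$.

4.1. *Reference densities.* The following construction is carried out for every listed matrix. We analyze it for the correct one, $S$. In coordinates in which $S=I$, we have
$$K^{-1}I\le V_j\le I,\qquad K=m^{O(1)}.\tag{12}$$
Put $a=\lceil\delta n/(3g)\rceil$ and $s=\lceil\log(2n^2/a^2)\rceil=O(m)$. Every relevant population has at least $a$ observations. For a vector of variables $e$, (3) gives
$$\operatorname{Av}\langle x_i-\mu_j,e\rangle^{2s}\preceq(3s)^{2s}|e|^{2s}.$$
For a symmetric matrix of variables $e$, Lemmas 2.1 and A.2, applied to $V_j^{1/2}eV_j^{1/2}$, give
$$\operatorname{Av}\big\langle\tfrac12(x_i-x_{i'})(x_i-x_{i'})^T-V_j,\,e\big\rangle^{2s}\preceq(3s)^{2s}|e|^{2s}.$$
Apply Lemma A.1 to the $n$ observations, with subset size $a$. Apply it again to the $n^2$ matrices $\frac12(x_i-x_{i'})(x_i-x_{i'})^T$, with subset size $a^2$. Project the resulting matrices onto the convex set $\{K^{-1}I\le V\le I\}$, and pair every listed vector with every listed matrix.

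We obtain $e^{O(m)}$ *reference densities* $\gamma_b=N_d(\theta_b)$, where $\theta_b$ consists of a mean and a covariance matrix. For each relevant $j$ there is a reference $b(j)$ with
$$|\theta_{b(j)}-(\mu_j,V_j)|\le\rho:=130s .$$
By Lemma A.3, there is a polynomial $q_j$ of degree at most
$$t=\big\lceil3K\big(2K^2\rho^2+\log(2/\delta^2)\big)\big\rceil=m^{O(1)}$$
such that $q_j^2\gamma_{b(j)}$ is a density and
$$d_{\rm TV}(\varphi_j,q_j^2\gamma_{b(j)})\le\delta.\tag{13}$$

4.2. *The density estimate.* Transform the references of all listed matrices back to the original coordinates and pool them. Their number is $L\le\exp(m^{O(1)})$. Let $p_b$ be the vector formed by an orthonormal basis, in $L^2(\gamma_b)$, of the polynomials of degree at most $t$. Consider the convex family of densities
$$\mathcal F=\Big\{\sum_{b=1}^L\gamma_b\,p_b^TM_bp_b\ \Big|\ M_b\ge0,\ \sum_b\operatorname{tr}M_b=1\Big\}.$$
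Its members are mixtures of the densities introduced by Gallant and Nychka (1987). Let $\hat f$ maximize the likelihood of *all* $n$ observations over $\mathcal F$. This is a semidefinite program, since it maximizes a geometric mean of linear functions.

No trimming is needed, because maximum likelihood over a convex family is robust in Hellinger distance; see Baraud and Birgé (2018). We include the short argument.

PROOF OF THEOREM 2.1(b). By (13), there is an $f_*\in\mathcal F$ with $d_{\rm TV}(f,f_*)\le2\delta$. Differentiating the log-likelihood from $\hat f$ toward $f_*$ gives
$$\sum_{i=1}^nf_*(x_i)/\hat f(x_i)\le n.$$
Put $\chi=2f_*/(f_*+\hat f)\in[0,2]$, with $0/0=0$. Since $2x/(1+x)\le(1+x)/2$ for $x\ge0$, it follows that $\sum_i\chi(x_i)\le n$. The outliers contribute nonnegative terms. Hence the average of $\chi$ over the regular observations is at most $1/(1-\varepsilon)\le1+2\varepsilon$.

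The sets $\{\chi>\lambda\}$ are covered by (T3). Therefore $\int\chi f\le1+2\varepsilon+\delta$ and $\int\chi f_*\le1+2\varepsilon+5\delta$. On the other hand,
$$\int\chi f_*-1=\frac12\int\frac{(f_*-\hat f)^2}{f_*+\hat f}\ge d_{\rm Bhatt}(f_*,\hat f).$$
We conclude that
$$d_{\rm Bhatt}(f,\hat f)\le2d_{\rm Bhatt}(f,f_*)+2d_{\rm Bhatt}(f_*,\hat f)\le4\varepsilon+14\delta.\qquad\square$$

4.3. *The partition.* For each listed matrix we use only its own references, in the coordinates of Section 4.1. Put
$$\rho'=\rho+4K\sqrt{\log(9^tL/\delta^2)}=m^{O(1)}.$$
Attach each observation to a reference whose density is largest at that point. Then form cells greedily. Choose a reference $b$ for which the number of unassigned observations attached to references within $2\rho'$ of $\theta_b$ is largest. Make these observations a cell, and repeat.

PROOF OF THEOREM 2.1(c). Call an observation *good* if it comes from a relevant population $j$ and is attached to a reference within $\rho'$ of $(\mu_j,V_j)$.

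Fix a relevant $j$ and write $\gamma=\gamma_{b(j)}$. Let $U$ be the union of the sets $\{\gamma_b\ge\gamma\}$ over all references farther than $\rho'$ from $(\mu_j,V_j)$. Each of these sets has $\gamma$-measure at most $\operatorname{aff}(\gamma,\gamma_b)$. So Lemma A.4 gives $\gamma(U)\le9^{-t}\delta^2$. Gaussian hypercontractivity gives $\|q_j\|_{L^4(\gamma)}^2\le3^t$, whence $\int_Uq_j^2\gamma\le\delta$ by the Cauchy–Schwarz inequality. By (13) and (T3), a fraction at most $3\delta$ of population $j$ falls into $U$. With (T1), all but $5\delta n$ regular observations are good.

By Lemma A.4 and the hypothesis, the parameters of different populations are more than $6\rho'$ apart. No cell therefore contains good observations from two populations. Assign to population $j$ the first cell that contains one of its good observations, or an empty cell if there is none.

When that cell was formed, the choice $b(j)$ would have collected all good observations of population $j$. So the cell is at least as large as their number. Hence it misses no more of them than it contains observations that are not good. In total, at most $(\varepsilon+5\delta)n$ good observations are missed, and at most $(\varepsilon+10\delta)n$ regular ones. $\square$

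Each semidefinite program above has size $n^{m^{O(1)}}$, and at most $\exp(m^{O(1)})\,d\log\Lambda$ of them are solved. This completes the proof of Theorem 2.1.

**5. The lower bound.** As in Diakonikolas, Kane and Stewart (2017), we hide in one direction a law on the line that shares many moments with $N_1(0,1)$. Here its weights are prescribed. The definition of $\iota$ is exactly what allows them to be packed into a quadrature rule.

LEMMA 5.1. *Let $\iota\ge C$ and $N=\lfloor c\iota\rfloor$. There are points $s_1,\dots,s_g\in\mathbb R$ at mutual distance at least $e^{-\iota}/g$, and a probability measure $Q$, such that*
$$(1-\varepsilon)\sum_jw_j\delta_{s_j}+\varepsilon Q$$
*has the same first $N$ moments as $N_1(0,1)$.*

PROOF. Let $H_k$ be the orthonormal Hermite polynomials. Let $t_a$ and $p_a$, $1\le a\le N$, be the nodes and weights of Gauss–Hermite quadrature. This rule is exact up to degree $2N-1$, so the matrix
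$$O=\big(\sqrt{p_a}\,H_k(t_a)\big)_{0\le k<N,\,1\le a\le N}$$
is orthogonal.

We use the classical bounds $|t_a|\le2\sqrt N$ and $|H_k(x)|\le2e^{x^2/4}$, and the identity $H_k'=\sqrt kH_{k-1}$. They show that the $H_k$, $k\le N$, and their first two derivatives are at most $e^{CN}$ in absolute value on $|x|\le2\sqrt N+2$. Since the columns of $O$ are orthonormal, it follows that $p_a\ge e^{-CN}$ and that the nodes are at least $e^{-CN}$ apart.

Regard the $p_a$ as the capacities of $N$ bins. Insert the masses $(1-\varepsilon)w_j$ in decreasing order, each into a bin with the largest free capacity. When $j$ is inserted, the free capacities sum to at least
$$(1-\varepsilon)\big(\varepsilon+W(w_j)+w_j\big).$$
If $w_j>e^{-\iota/2}$, the definition of $\iota$ gives $\varepsilon+W(w_j)\ge\iota w_j/2\ge Nw_j$, so the mass fits. A smaller mass goes into a bin with positive free capacity, and so overfills it by at most $e^{-\iota/2}$. Finally, distribute the mass $\varepsilon$ over the remaining free capacity. The content of bin $a$ now differs from $p_a$ by at most $Ne^{-\iota/2}$.

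For $\Delta\in\mathbb R^N$, put the outlier mass of bin $a$ at $t_a+\Delta_a$. Put population $j$, if it lies in that bin, at $s_j=t_a+\Delta_a+je^{-\iota}/g$. Let $F(\Delta)$ be the vector of the integrals of $H_1,\dots,H_N$ with respect to this measure. By Taylor's formula, for $|\Delta|\le1$,
$$F(\Delta)=\Gamma\Delta+E(\Delta),\qquad|E(\Delta)|\le e^{CN}\big(|\Delta|^2+e^{-\iota/2}\big),$$
where $\Gamma=\operatorname{diag}(\sqrt k)_{1\le k\le N}\,O\operatorname{diag}(\sqrt{p_a})$. In particular, $\|\Gamma^{-1}\|\le e^{CN}$.

If $c$ is small enough, $\Delta\mapsto-\Gamma^{-1}E(\Delta)$ maps the ball of radius $e^{-\iota/4}$ continuously into itself. Brouwer's theorem yields a zero of $F$ in this ball. The spacing of the $s_j$ follows from their offsets and from the spacing of the nodes. $\square$

PROOF OF THEOREM 2.2. Put $\sigma=g^{-2}e^{-2\iota}$. Replace a variable $X$ having the law of Lemma 5.1 with $\sqrt{1-\sigma^2}\,X+\sigma\zeta$, where $\zeta$ is an independent standard normal variable. Its first $N$ moments are still normal. Use this law in the direction $v$, and an independent standard normal law in the orthogonal complement. The result is $(1-\varepsilon)f_v+\varepsilon Q_v$, where
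$$f_v=\sum_jw_jN_d\big(\sqrt{1-\sigma^2}\,s_jv,\ I-(1-\sigma^2)vv^T\big).$$
Part (a) follows from the spacing of the $s_j$.

Part (b) is now an instance of Diakonikolas, Kane, Ren and Sun [(2023), Theorem 1.5], in the form stated by Diakonikolas et al. (2025). If a law on the line matches $N$ normal moments and $d\ge(N\log d)^2$, then distinguishing its hidden-direction versions from $N_d(0,I)$ requires $2^{d^{\Omega(1)}}$ queries or a tolerance $d^{-\Omega(N)}$.

For (c), consider the $g$ slabs of half-width $\sqrt\sigma$ around the means, orthogonal to $v$. They carry $f_v$-mass at least $1-\sigma$ and standard normal mass at most $e^{-\iota}$. Hence $d_{\rm Bhatt}(f_v,N_d(0,I))>4/5$, and no density is within $1/5$ of both. The law $N_d(0,I)$ is itself a contaminated mixture with the given weights. An estimator with error $1/5$ would therefore solve the testing problem in (b). $\square$

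## APPENDIX: TECHNICAL PRELIMINARIES

The first lemma is a form of the list decoding of Kothari, Steinhardt and Steurer (2018). The minimum-norm device in its proof is taken from Karmalkar, Klivans and Kothari (2019).

LEMMA A.1. *Let $v_1,\dots,v_N\in\mathbb R^D$, $B>0$ and $\alpha=a/N$ with an integer $1\le a\le N$. Let $s\ge\log(2/\alpha)$ be an integer. In time $(2ND)^{O(s^2)}$ one can list at most $4/\alpha$ points with the following property. Whenever $\#G\ge a$ and*
$$\frac1N\sum_{i\in G}\langle v_i-c_*,e\rangle^{2s}\preceq B^{2s}|e|^{2s}$$
*as polynomials in $e$, some listed point is within $30B$ of $c_*$.*

PROOF. We may assume $\#G=a$. Use Boolean variables $y_i$ with $\sum y_i=a$, a vector $c$ and a matrix $Q$. Impose, coefficient by coefficient in $e$, the identity
$$B^{2s}|e|^{2s}-\frac1N\sum_iy_i\langle v_i-c,e\rangle^{2s}=|Qe^{\otimes s}|^2 .$$
There is a real solution with $y=1_G$. If the system has no pseudo-expectation, return the empty list.

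Among the pseudo-expectations of degree $O(s)$, choose one for which $\bar y=\tilde Ey$ minimizes $|\bar y|^2$ to within $a^3/(4N^2)$. Let $y^*$ be the point of least norm in the closure of the feasible vectors $\bar y$. By convexity, $\langle y^*,1_G\rangle\ge|y^*|^2\ge a^2/N$ and $|\bar y-y^*|^2\le a^3/(4N^2)$. Hence $\sum_{i\in G}\bar y_i\ge\alpha^2N/2$.

Put $\Delta=c-c_*$ and $Y=N^{-1}\sum_{i\in G}y_i$. Since $|\Delta|^2=\langle v_i-c_*,\Delta\rangle-\langle v_i-c,\Delta\rangle$, the substitution $e=\Delta$ gives
$$Y|\Delta|^{4s}\preceq(2B)^{2s}|\Delta|^{2s}.$$
Multiplying by $Y$ and using the Cauchy–Schwarz inequality, we obtain $\tilde E[Y|\Delta|^{2s}]\le(2B)^{2s}$.

For $\bar y_i>0$, give the point $c_i=\tilde E[y_ic]/\bar y_i$ the weight $\bar y_i$. Jensen's inequality for the functional $\tilde E[y_i\,\cdot\,]/\bar y_i$, valid by (S2), shows that
$$\sum_{i\in G}\bar y_i|c_i-c_*|^{2s}\le N(2B)^{2s}.$$
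Since $9^{-s}\le\alpha^2/4$, the points within $6B$ of $c_*$ have total weight at least $\alpha^2N/4$.

Keep those $c_i$ that have weight at least $\alpha^2N/4$ within distance $12B$. From these, list a maximal family with mutual distances above $24B$. The total weight is $\alpha N$, so the family has at most $4/\alpha$ members. By maximality, one of them is within $30B$ of $c_*$. $\square$

LEMMA A.2. *For standard normal $\zeta$ and a symmetric matrix of variables $e$, we have $E(\zeta^Te\zeta-\operatorname{tr}e)^{2s}\preceq(2s)^{2s}|e|^{2s}$.*

PROOF. The form $x^{2s}-y^{2s}-2sy^{2s-1}(x-y)$ is a sum of squares, so Jensen's inequality holds for $\preceq$. The left-hand side is therefore
$$\preceq E(\zeta^Te\zeta-\zeta'^Te\zeta')^{2s}=4^sE(a^Teb)^{2s},$$
where $\zeta'$ is an independent copy of $\zeta$, and $a,b$ are independent and standard normal. By Wick's formula, the last expectation is a sum of $((2s-1)!!)^2\le s^{2s}$ products of traces $\operatorname{tr}e^{2k}$, the numbers $k$ in each product summing to $s$. Lagrange's identity gives $0\preceq\operatorname{tr}e^{2k}=|e^k|^2\preceq|e|^{2k}$. $\square$

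LEMMA A.3. *Let $\varphi$ and $\gamma$ be normal densities with covariance matrices between $K^{-1}I$ and $I$, whose parameters are at distance at most $\rho$. If $t\ge3K(2K^2\rho^2+\log(2/\delta^2))$, there is a polynomial $q$ of degree at most $t$ with $\int q^2\gamma=1$ and $d_{\rm TV}(\varphi,q^2\gamma)\le\delta$.*

PROOF. After an affine map, $\gamma=N_d(0,I)$ and $\varphi=N_d(\mu,\operatorname{diag}\lambda_i)$, where
$$K^{-1}\le\lambda_i\le K,\qquad K|\mu|^2+\sum_i(\lambda_i-1)^2\le K^2\rho^2 .$$
The function $\psi=\sqrt{\varphi/\gamma}$ has norm one in $L^2(\gamma)$. Let $P_k$ be the squared norm of its Hermite component of degree $k$. The series $G(z)=\sum_kP_kz^k$ is a product over the coordinates, so we first consider $d=1$.

Put $\beta=(\lambda-1)/(\lambda+1)$ and $\nu=\mu/(1+\lambda)$. The Hermite coefficients $c_k$ of $\psi$ satisfy
$$\sum_k\frac{c_kx^k}{\sqrt{k!}}=\int\psi(y)e^{xy-x^2/2}\gamma(y)\,dy=c_0e^{\nu x+\beta x^2/2}.$$
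Replace $x$ with $\sqrt z\,x$ and integrate the squared modulus against $\pi^{-1}e^{-|x|^2}$ over the complex plane. Since $G(1)=1$, this gives
$$G(z)=\Big(\frac{1-\beta^2}{1-\beta^2z^2}\Big)^{1/2}\exp\frac{\nu^2(z-1)}{(1-\beta z)(1-\beta)},\qquad|\beta|z<1 .$$
Take $z=1+1/(2K)$. Then $1-|\beta|\ge1/K$ and $1-|\beta|z\ge1/(2K)$, so $\log G(z)\le\frac54\beta^2+K\nu^2$.

Summing over the coordinates, we obtain $\log G(z)\le2K^2\rho^2$ in any dimension. As $\log z\ge1/(3K)$, it follows that
$$\sum_{k>t}P_k\le z^{-t}G(z)\le\delta^2/2.$$
Let $q$ be the normalized projection of $\psi$ onto the polynomials of degree at most $t$. Then $\operatorname{aff}(\varphi,q^2\gamma)\ge\int q\psi\gamma\ge1-\delta^2/2$, which implies the claim. $\square$

LEMMA A.4. *If two normal densities have covariance matrices between $K^{-1}I$ and $I$, and parameters at distance $\Delta$, then*
$$\Delta^2/(16K^2)\le-\log\operatorname{aff}\le K^3\Delta^2 .$$

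PROOF. Let the parameters be $(\mu,V)$ and $(\mu',V')$, and let $\lambda_i\in[K^{-1},K]$ be the eigenvalues of $V^{-1}V'$. Then
$$-\log\operatorname{aff}=\frac14(\mu-\mu')^T(V+V')^{-1}(\mu-\mu')+\frac14\sum_i\log\Big(1+\frac{(\lambda_i-1)^2}{4\lambda_i}\Big).$$
Now use $x/(1+x)\le\log(1+x)\le x$ and $|V-V'|^2\le\sum_i(\lambda_i-1)^2\le K^2|V-V'|^2$. $\square$
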